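\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{exms}[thm]{Examples}
\numberwithin{equation}{section}

\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\F}{\mathbb F}
\newcommand{\C}{\mathbb C}
\newcommand{\sN}{\mathcal N}
\newcommand{\sF}{\mathcal F}
\newcommand{\sY}{\mathcal Y}
\newcommand{\THH}{\operatorname{THH}}
\newcommand{\TC}{\operatorname{TC}}
\newcommand{\TP}{\operatorname{TP}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\can}{\operatorname{can}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\od}{\operatorname{od}}

\begin{document}
\title[$K$-groups of monomial complete intersections]{A splitting theorem and the $K$-groups of monomial complete intersections}
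\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{algebraic $K$-theory, truncated polynomial algebra, group algebra}
\subjclass[2020]{Primary 19D50; Secondary 19D55, 13F35}

\begin{abstract}
We compute all algebraic $K$-groups of every monomial complete intersection over a perfect field of characteristic $p>0$. This includes the truncated polynomial algebras in several variables with exponents divisible by $p$, the case left open by Angeltveit, Gerhardt, Hill and Lindenstrauss.

We deduce a closed formula for the $K$-groups of the group algebra of any finite abelian group over a finite field.
\end{abstract}

\maketitle

\section{Introduction}
There are few singular rings whose algebraic $K$-groups are known in all degrees. Over a perfect field $k$ of characteristic $p>0$, L. Hesselholt and I. Madsen \cite{HM1}, \cite{HM2} computed those of $k[x]/(x^a)$ in terms of big Witt vectors, and Hesselholt \cite{H} computed those of $k[x,y]/(xy)$. New proofs in the one-variable case were given in \cite{Sp} and \cite{Su}.

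V. Angeltveit, T. Gerhardt, M. Hill and A. Lindenstrauss \cite{AGHL} took up the problem for $k[x_1,\dots,x_d]/(x_1^{a_1},\dots,x_d^{a_d})$. They described the relative $K$-theory spectrum by iterated cofibers, and found the groups when $p$ divides none of the $a_j$. The case left open contains the group algebras of finite abelian $p$-groups, for which every $a_j$ is a power of $p$. For these, $K_2$ was computed in \cite{Ma} when the group is elementary abelian and $k$ is finite. Their topological cyclic homology was expressed in \cite{LRRV} as a homotopy colimit over cyclic subgroups. We are not aware of an earlier formula for the groups in all degrees and for general exponents.

We give such a formula, and it covers all monomial complete intersections
\begin{equation}\label{eqn:R}
R=k[x_1,\dots,x_d]/(f_1,\dots,f_c),\qquad f_i=\prod_{j\in S_i}x_j^{a_j}.
\end{equation}
Here the $S_i$ are disjoint nonempty subsets of $\{1,\dots,d\}$ and $a_j\ge1$. Put $W=W(k)$ and $W_r=W/p^r$. A $W$-module $L$ of finite length is determined by the numbers $\rho_r(L)=\dim_k p^rL/p^{r+1}L$, since
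\begin{equation}\label{eqn:rho}
L\simeq\bigoplus_{r\ge0}W_{r+1}^{\,\rho_r(L)-\rho_{r+1}(L)}.
\end{equation}

For $0\ne m\in\N^d$, let $s(m)$ be the number of its nonzero coordinates and let $v(m)$ be the largest $r$ with $m\in p^r\N^d$. Put $\theta_i=\min_{j\in S_i}m_j/a_j$, and let $I_i\subset S_i$ be the set where the minimum is attained. Let $\epsilon_i=1$ if $p^{v(m)+1}$ divides $a_j$ for all $j\in I_i$, and let $\epsilon_i=0$ otherwise. Define
\[
\eta_i=\begin{cases}
z^{2\theta_i-2}\Bigl(1-\dfrac{1-\epsilon_iz}{(1+z)^{|I_i|-1}}\Bigr)&\text{if $\theta_i$ is a positive integer,}\\[6pt]
z^{2\lfloor\theta_i\rfloor}&\text{otherwise,}
\end{cases}
\]
\[
H_m(z)=\frac{z(1+z)^{s(m)-1}}{1-z^2}\prod_{i=1}^c\eta_i\in\Z[[z]].
\]
Let $\sN$ be the set of $m$ such that $x^m$ is nilpotent in $R$, that is, such that some $\theta_i$ is positive.

\begin{thm}\label{thm:main}
Let $R$ be as in \eqref{eqn:R}. For each $n\ge0$, there is an isomorphism of abelian groups
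\[
K_n(R)\simeq K_n(k)\oplus\bigoplus_{m\in\sN,\ v(m)=0}L_n(m),
\]
where $L_n(m)$ is the $W$-module of finite length for which $\rho_r(L_n(m))$ is the coefficient of $z^n$ in $H_{p^rm}(z)$, for all $r\ge0$.
\end{thm}

For the rings of \cite{AGHL}, this takes the following form.

\begin{thm}\label{thm:trunc}
Let $R=k[x_1,\dots,x_d]/(x_1^{a_1},\dots,x_d^{a_d})$, with arbitrary $a_j\ge1$. Then $K_n(R)\simeq K_n(k)\oplus L_n$, where $L_n$ is a $W$-module of finite length and
\[
\sum_{n}\rho_r(L_n)z^n=\frac{z}{1-z^2}\sum_m(1+z)^{s(m)-1}\prod_{m_j\ne0}z^{\lfloor m_j/a_j\rfloor+\lceil m_j/a_j\rceil-1}.
\]
The sum runs over those $m\neq 0$ with $v(m)=r$ for which $p^{r+1}$ divides $a_j$ whenever $m_j$ is a positive multiple of $a_j$.
\end{thm}

For group algebras, the sum can be evaluated.

\begin{thm}\label{thm:group}
Let $G$ be a finite abelian $p$-group and let $d_r=\dim_{\F_p}p^rG/p^{r+1}G$. Then $K_n(k[G])\simeq K_n(k)\oplus L_n$, where $L_n$ is a $W$-module of finite length and
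\[
\sum_n\rho_r(L_n)z^n=\bigl(|p^rG|-|p^{r+1}G|\bigr)\,\frac{z}{(1-z^2)^2(1-z)^{d_r-1}}.
\]
\end{thm}

With Quillen's computation for finite fields \cite{Q}, this determines $K_*(\F_q[G])$ for every finite abelian group $G$ (see \S\ref{sec:groups}).

As in \cite{Sp} and \cite{HN}, we apply the Nikolaus--Scholze formula for $\TC$ to the weights $m,pm,p^2m,\dots$. For $k[x]/(x^a)$, in a given degree, the Frobenius is bijective up to some weight and the canonical map is bijective from there on. With several variables, there can be weights where neither is bijective, and one must control differentials and extensions. We show that their difference is surjective on homotopy groups and splits at each step (Theorem~\ref{thm:split}). This comes from the module structure over $\TC^-(k)$, and the only information it needs about the Frobenius is in one variable. A geometric decomposition (Proposition~\ref{prop:wedge}) brings monomial hypersurfaces into the same setting. The resulting isomorphisms are not canonical.

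\vskip .2cm

\noindent\textbf{Conventions:} Throughout, $k$ is a perfect field of characteristic $p>0$, and $0\in\N$. We write $\T$ for the circle group and $C_l$ for its subgroup of order $l$. Let $\C(i)$ be the character $\zeta\mapsto\zeta^i$ and let $\lambda_q=\C(1)\oplus\dots\oplus\C(q)$. A \emph{$\T$-equivalence} is a $\T$-map that is a weak equivalence on the fixed points of every closed subgroup. For a pointed $\T$-space $Z$, we write $\Phi Z$ for $Z^{C_p}$, with $\T$ acting through $\T\simeq\T/C_p$.

\section{Cyclic bar constructions}\label{sec:bar}

Let $\Pi$ be the pointed monoid that consists of $0$ and the monomials of $R$. The cyclic bar construction of a commutative monoid is the space of finite configurations on the circle with labels in the monoid. So $B^{\rm cy}(\Pi)=\bigvee_{m\in\N^d}X(m)$, where
\[
X(m)=D(m)_+/\Delta(m)_+,\qquad D(m)=\prod_{j=1}^d\Sym^{m_j}(\T).
\]
A point of $D(m)$ is a tuple $(D_j)$ of effective divisors on the circle. It lies in $\Delta(m)$ if there are $i$ and $\zeta\in\T$ with $D_j\ge a_j[\zeta]$ for all $j\in S_i$. The group $\T$ acts by rotation. Pulling back divisors along $\zeta\mapsto\zeta^p$ gives a homeomorphism
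\begin{equation}\label{eqn:fixed}
X(m)\simeq\Phi X(pm).
\end{equation}

\subsection{Basic spaces}
For $g,\mu\ge1$, let $X_g(\mu)$ be the space $X(\mu)$ of the ring $k[x]/(x^g)$. For $q\ge0$, let $Y_q(\mu)=S^{\lambda_q}\wedge(\T/C_\mu)_+$.

\begin{thm}[{\cite[Theorem B]{HM2}}]\label{thm:HM}
Let $q=\lceil\mu/g\rceil-1$. If $g\nmid\mu$, then $X_g(\mu)$ is $\T$-equivalent to $Y_q(\mu)$. If $g\mid\mu$, it is $\T$-equivalent to the cofiber of the projection $Y_q(\mu/g)\to Y_q(\mu)$.
\end{thm}

For $g=1$ this is trivial, since $X_1(\mu)$ is a point.

\begin{defn}
The spaces $X_g(\mu)$ and $Y_q(\mu)$ are the \emph{basic spaces of level $\mu$}. Those of the form $X_g(\mu)$ with $g\mid\mu$ are \emph{of torsion type}. We attach an even and an odd integer to each basic space:
\[
(\ev,\od)=\begin{cases}(2\lfloor\mu/g\rfloor,\ 2\lceil\mu/g\rceil-1)&\text{for }X_g(\mu),\\ (2q,\ 2q+1)&\text{for }Y_q(\mu).\end{cases}
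\]
\end{defn}

\begin{lem}\label{lem:mono}
Let $Z$ be a basic space whose level $\mu$ is divisible by $p$. Then $\Phi Z$ is basic of level $\mu/p$, with $\ev(\Phi Z)\le\ev(Z)$ and $\od(\Phi Z)\le\od(Z)$. If $Z$ is of torsion type, then $\ev(\Phi Z)\le\ev(Z)-2$.
\end{lem}

\begin{proof}
We have $\Phi X_g(\mu)=X_g(\mu/p)$ by \eqref{eqn:fixed}, and $\Phi Y_q(\mu)=Y_{\lfloor q/p\rfloor}(\mu/p)$. The inequalities follow.
\end{proof}

\subsection{A wedge decomposition}
Let $M_q$ be the space of probability measures on $\T$ supported on at most $q$ points, so that $M_0=\emptyset$. We use three classical facts.
\begin{enumerate}
\item The first $q$ moments identify $M_q$ with the boundary of a $\T$-stable convex body in $\lambda_q$ that has $0$ in its interior \cite{Ca}. So $M_q$ is $\T$-homeomorphic to the unit sphere of $\lambda_q$.
\item For $n\ge1$, the fibers of the multiplication map $\Sym^n(\T)\to\T$ are $(n-1)$-simplices \cite{Mo}.
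\item A continuous semialgebraic surjection of compact semialgebraic sets with contractible fibers is a homotopy equivalence. This follows from \cite{Sm}, since such sets can be triangulated.
\end{enumerate}
The proof below resolves $\Delta(m)$ by simplices, a device due to Vassiliev \cite{V}. The trigonometric moment curve also underlies the proof of Theorem~\ref{thm:HM}.

\begin{prop}\label{prop:wedge}
Let $R=k[x_1,\dots,x_d]/(x_1^{a_1}\cdots x_d^{a_d})$ and suppose that all $m_j$ are positive. Let $\theta=\min_jm_j/a_j$ and let $I$ be the set where the minimum is attained. Put $g=\gcd_{j\in I}a_j$ and $\mu=g\theta=\gcd_{j\in I}m_j$. Let $U$ be a pointed torus of dimension $|I|-1$ with trivial action. Then, after one suspension, $X(m)$ is $\T$-equivalent to
\[
\Bigl(X_g(\mu)\vee\bigl(Y_{\lceil\theta\rceil-1}(\mu)\wedge U\bigr)\Bigr)\wedge\bigwedge_{j\notin I}Y_0(m_j).
\]
\end{prop}

\begin{proof}
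Put $q=\lfloor\theta\rfloor$ and $q'=\lceil\theta\rceil-1$. Call $\zeta\in\T$ a bad point of $(D_j)\in D(m)$ if $D_j\ge a_j[\zeta]$ for all $j$. There are at most $q$ bad points. Let $\widetilde\Delta\subset D(m)\times M_q$ be the set of pairs $((D_j),\nu)$ such that $\nu$ is supported on bad points. It is closed and semialgebraic.

Let $V=\T^d$, on which $\zeta\in\T$ acts by translation by $(\zeta^{m_j})_j$. Multiplying the points of each divisor gives a $\T$-map $D(m)\to V$. Let $\Delta'$ be the image of $\widetilde\Delta$ in $V\times M_q$. We claim that the three surjections
\[
D(m)\to V,\qquad\widetilde\Delta\to\Delta(m),\qquad\widetilde\Delta\to\Delta'
\]
are $\T$-equivalences. None of these spaces has a $\T$-fixed point. By (3), it is enough to show that the fiber over a $C_l$-fixed point has a contractible $C_l$-fixed set.

A fiber of the second map is a simplex with an affine action, so its fixed set is nonempty and convex. For the third map, suppose that $\nu$ has $e$ atoms, and subtract $a_j$ times the support of $\nu$ from $D_j$. The fiber becomes a product over $j$ of spaces of effective divisors of degree $m_j-ea_j$ with prescribed product. A factor of degree zero is a point, since the fiber is nonempty. Over a $C_l$-fixed point, $l$ divides $e$ and each $m_j$. The invariant divisors in a factor of positive degree are then the pull-backs along $\zeta\mapsto\zeta^l$ of the divisors of degree $(m_j-ea_j)/l$ with a prescribed product. They form a simplex by (2). The same argument with $e=0$ applies to the first map. This proves the claim. Hence $X(m)$ is $\T$-equivalent to the mapping cone of $\Delta'_+\to V_+$.

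We now describe $\Delta'$. We have $m_j-ea_j>0$ unless $e=\theta$ and $j\in I$. So $\Delta'=(V\times M_{q'})\cup\Gamma$, where $\Gamma$ is empty if $\theta\notin\Z$. If $\theta\in\Z$, then $\Gamma$ consists of the pairs $(\tau,\nu)$ such that $\nu$ has exactly $\theta$ atoms and $\tau_j=\pi(\nu)^{a_j}$ for $j\in I$. Here $\pi(\nu)$ is the product of the atoms.

The integers $a_j/g$ for $j\in I$ have no common factor. So the circle $P=\{(w^{a_j/g})_{j\in I}: w\in\T\}$ is a direct factor of $\T^I$. The action on $\T^I$ is translation by the element $w=\zeta^\mu$ of $P$. Thus
\[
V=V'\times P\times U,\qquad V'=\prod_{j\notin I}\T/C_{m_j},\qquad P=\T/C_\mu.
\]
In these coordinates, $\Gamma$ is given by requiring the $P$-coordinate to be $\pi(\nu)^g$ and the $U$-coordinate to be $1$. Let $\Delta'_0\subset P\times M_q$ be the space $\Delta'$ for the one-variable data $(g,\mu)$, which have the same $\theta$. Then
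\[
\Delta'=V'\times\bigl((P\times U\times M_{q'})\cup_{P\times\{1\}\times M_{q'}}\Delta'_0\bigr).
\]
By (1), the mapping cone of $(P\times M_{q'})_+\to P_+$ is $Y:=Y_{q'}(\mu)$. By the claim, that of $\Delta'_{0+}\to P_+$ is $\T$-equivalent to $X_g(\mu)$. It follows that $X(m)$ is $\T$-equivalent to the smash product of $V'_+$ with the homotopy pushout of
\[
Y\wedge U_+\longleftarrow Y\longrightarrow X_g(\mu).
\]
After one suspension, $S^0\to U_+$ is the inclusion of a wedge summand with complement $\Sigma U$. This gives the decomposition.
\end{proof}

\section{A splitting theorem}\label{sec:split}
In this section, we compute the contribution to $\TC$ of a smash product of basic spaces.

\subsection{Modules over $\TC^-(k)$}
Put $E=\THH(k)$, $A=E^{h\T}=\TC^-(k)$ and $B=E^{t\T}=\TP(k)$. There are two maps of commutative ring spectra $\can,\varphi:A\to B$. We recall the following from \cite[\S IV.4]{NS} and \cite[Propositions 6.2, 6.3]{BMS}. The homotopy rings are
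\[
A_*=W[u,t]/(ut-p),\qquad B_*=W[t^{\pm1}],\qquad|u|=2,\quad|t|=-2.
\]
The map $\can$ inverts $t$, and it is injective on these rings. The map $\varphi$ is the Frobenius automorphism $\sigma$ on $W$, and
\[
\varphi(u)\in W^\times t^{-1},\qquad\varphi(t)\in W^\times pt.
\]
There is also a $\T$-equivariant map of commutative ring spectra $H\Z\to E$, for the trivial action on $H\Z$. We take $t$ to be the image of the generator of $H^2(B\T,\Z)$. This generates $A_{-2}$ because its image in $H^2(B\T,k)$ is nonzero.

Let $Y$ be a bounded below spectrum with $\T$-action whose underlying spectrum is an $H\F_p$-module. Each homotopy group of $Y_{h\T}$ is killed by a power of $p$, and $Y^{h\T}$ is $p$-complete. By the norm sequence $\Sigma Y_{h\T}\to Y^{h\T}\to Y^{t\T}$, so is $Y^{t\T}$. Hence $Y^{t\T}\simeq(Y^{tC_p})^{h\T}$ by \cite[Lemma II.4.2]{NS}.

For a pointed $\T$-space $Z$, put $A(Z)=(E\otimes Z)^{h\T}$ and $B(Z)=(E\otimes Z)^{t\T}$. We have $\can:A(Z)\to B(Z)$. The cyclotomic Frobenius of $E$ gives
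\begin{equation}\label{eqn:frob}
E\otimes\Phi Z\to E^{tC_p}\otimes\Phi Z\to(E\otimes Z^{C_p})^{tC_p}\to(E\otimes Z)^{tC_p}.
\end{equation}
On homotopy fixed points, this induces $\varphi:A(\Phi Z)\to B(Z)$.

\begin{lem}\label{lem:cells}
Let $Z$ be a basic space of level $\mu$. Put $\delta(Z)=g$ if $Z=X_g(\mu)$ is of torsion type, and $\delta(Z)=\mu t$ otherwise. There is a cofiber sequence of $E$-modules with $\T$-action
\[
\Sigma^{\ev(Z)-1}E\xrightarrow{\ \delta(Z)\ }\Sigma^{\od(Z)}E\longrightarrow E\otimes Z.
\]
\end{lem}

\begin{proof}
By the Thom isomorphism, $H\Z\otimes S^\lambda\simeq\Sigma^{2\dim\lambda}H\Z$ as $H\Z$-modules with $\T$-action, for any complex representation $\lambda$. In the cofiber sequence $(\T/C_\mu)_+\to S^0\to S^{\C(\mu)}$, the second map becomes the Euler class $\mu t$. If $g\mid\mu$, the suspension of the cofiber of $(\T/C_{\mu/g})_+\to(\T/C_\mu)_+$ is the cofiber of the map $S^{\C(\mu/g)}\to S^{\C(\mu)}$ of degree $g$. This map becomes $g\in H^0(B\T,\Z)$. Now apply Theorem~\ref{thm:HM} and extend scalars to $E$.
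\end{proof}

So $A(Z)$ has a two-step filtration. Its submodule $\Sigma^{\od(Z)}A$ will be called the \emph{odd cell}, and the quotient $\Sigma^{\ev(Z)}A$ the \emph{even cell}.

\begin{defn}
A \emph{product of height $r$} is a smash product $Z=Z^1\wedge\dots\wedge Z^s$ of basic spaces, with $s\ge1$, such that the least $p$-adic valuation of their levels is $r$. The factors are part of the data.
\end{defn}

If $r\ge1$, then $\Phi Z$ is a product of height $r-1$.

\begin{lem}\label{lem:kunneth}
Let $Z$ be a product of height $r$. Then
\[
A(Z)\simeq A(Z^1)\otimes_A\dots\otimes_AA(Z^s),\qquad B(Z)\simeq B\otimes_{\can}A(Z).
\]
If $r\ge1$, then the linearization $\varphi^\sharp:B\otimes_\varphi A(\Phi Z)\to B(Z)$ is an equivalence, and it is the tensor product over $B$ of the maps $\varphi^\sharp$ of the factors.
\end{lem}

\begin{proof}
Let $N$ and $N'$ be $E$-modules with $\T$-action. The maps
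\[
N^{h\T}\otimes_AN'^{h\T}\to(N\otimes_EN')^{h\T},\qquad B\otimes_{\can}N^{h\T}\to N^{t\T}
\]
are equivalences for $N=E$. Hence they are equivalences for every $N$ built from $E$ by finitely many shifts and cofibers. With Lemma~\ref{lem:cells}, this proves the first assertion.

The second map in \eqref{eqn:frob} is an equivalence because $\Phi Z$ is a finite complex. The third is an equivalence because $Z/Z^{C_p}$ is a finite free pointed $C_p$-complex. Taking $N=E\otimes\Phi Z$ and $N'=E^{tC_p}$ above, we see that $\varphi^\sharp$ is an equivalence. It is compatible with smash products because all functors and natural maps in its construction are lax symmetric monoidal.
\end{proof}

\subsection{Koszul complexes}
Let $Z$ be a product of height $r$ and put $\delta_i=\delta(Z^i)$. Consider the factors $X_g(\mu)$ of $Z$ such that the prime-to-$p$ part of $g$ divides $\mu$. Let $\alpha$ be the least $p$-adic valuation of $g$ among these factors, with $\alpha=\infty$ if there are none. Note that $Z$ and $\Phi Z$ have the same $\alpha$ when $r\geq 1$.

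\begin{lem}\label{lem:pivot}
There is an index $j$ such that $\delta_j$ divides every $\delta_i$ in $A_*$. If $r<\alpha$, then $\delta_j\in W^\times p^rt$. If $r\ge\alpha$, then $\delta_j\in W^\times p^\alpha$ and $Z^j$ is of torsion type.
\end{lem}

\begin{proof}
If $Z^i$ is of torsion type, then $p^\alpha\mid\delta_i$. Otherwise $p^rt\mid\delta_i$.

Suppose $r<\alpha$, and choose a factor whose level has valuation $r$. It is not of torsion type, for that would give $\alpha\le r$. Since $p^rt$ divides $p^{r+1}$, this factor has the required property. Suppose $r\ge\alpha$, and choose a factor $X_g(\mu)$ that realizes $\alpha$. Since $p^r\mid\mu$, we have $g\mid\mu$. This factor has the required property.
\end{proof}

Fix such a $j$ and put $\delta=\delta_j$. The tensor product of the two-step filtrations is a finite filtration of $A(Z)$, and it induces one of $B(Z)$. The $E^1$-page for $A(Z)$ is the Koszul complex of the $\delta_i$ over $A_*$. It has a basis $e_J$ indexed by the subsets $J\subset\{1,\dots,s\}$, with
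\[
|e_J|=\sum_{i\in J}\ev(Z^i)+\sum_{i\notin J}\od(Z^i),\qquad\partial e_J=\sum_{i\in J}\pm\delta_ie_{J\setminus\{i\}}.
\]
As $A_*$ is a domain, each nonempty $J$ gives a cycle
\[
w_J=\delta^{-1}\partial e_J,\qquad|w_J|=|e_J|-1-|\delta|.
\]

\begin{lem}\label{lem:koszul}
The $E^2$-page for $A(Z)$ is a free $A_*/\delta$-module on the classes $w_J$ with $j\in J$. The spectral sequence degenerates at $E^2$, and $\pi_*A(Z)$ is a free $A_*/\delta$-module on generators of the same degrees. The same holds with $B$ in place of $A$.
\end{lem}

\begin{proof}
For $j\in J$, the cycle $w_J$ is $\pm e_{J\setminus\{j\}}$ plus a combination of the $e_{J'}$ with $j\in J'$. So the $e_J$ and $w_J$ with $j\in J$ form a basis of $E^1$. Since $\partial e_J=\delta w_J$, the description of $E^2$ follows.

Let $A/\delta$ be the cofiber of $\delta:\Sigma^{|\delta|}A\to A$. Its homotopy is $A_*/\delta$, which lies in even degrees. The map $\delta:\Sigma^{|\delta|}A/\delta\to A/\delta$ vanishes on $\Sigma^{|\delta|}A$. So it factors through $\Sigma^{2|\delta|+1}A$, and is therefore null. Hence every $\delta_i$ acts as zero on $A(Z^j)$. By Lemma~\ref{lem:kunneth},
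\[
A(Z)\simeq\bigoplus_{J\ni j}\Sigma^{|e_{J\setminus\{j\}}|}A/\delta.
\]
As $|e_{J\setminus\{j\}}|=|w_J|$, the $E^2$-page and the abutment have the same finite length in each degree. So the spectral sequence degenerates. For $B$, invert $t$.
\end{proof}

The next lemma is the main step.

\begin{lem}\label{lem:span}
Let $Z$ be a product of height $r\ge1$. For every $n$,
\[
\pi_nB(Z)=\varphi\bigl(\pi_nA(\Phi Z)\bigr)+\can\bigl(t\,\pi_{n+2}A(Z)\bigr).
\]
\end{lem}

\begin{proof}
If $\alpha=0$, then $B(Z)=0$. So we may assume $\alpha\ge1$. Then $p$ divides every $\delta_i$. We mark the objects attached to $\Phi Z$ with a prime.

Consider the equivalence $\varphi^\sharp:B\otimes_\varphi A(\Phi Z^i)\to B(Z^i)$. The induced map from the odd cell of its source to the even cell of its target is null, because $B_*$ is even. So it refines to a filtered map. This is multiplication by homogeneous elements $b,b_0\in B_*$ on the odd and even cells respectively, with $b\,\varphi(\delta'_i)=\pm b_0\delta_i$. On homotopy, $b$ gives an isomorphism $B_*/\varphi(\delta'_i)\to B_*/\delta_i$ up to shift, and the target is nonzero. Hence $b$ is a unit, and $\varphi(\delta'_i)$ is a unit multiple of $\delta_i$. So $b_0$ is a unit too.

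By Lemma~\ref{lem:kunneth}, $\varphi:A(\Phi Z)\to B(Z)$ now refines to a filtered map that sends $e'_J$ to a unit multiple of $e_J$ on $E^1$. By Lemma~\ref{lem:pivot}, $\varphi(\delta')$ is a unit multiple of $\delta$ in $B_*$. So $\varphi(w'_J)$ is a unit multiple of $w_J$, for every nonempty $J$.

We claim that
\begin{equation}\label{eqn:degree}
|w'_J|\le|w_J|\qquad\text{whenever }j\in J.
\end{equation}
We have $|e'_J|\le|e_J|$ by Lemma~\ref{lem:mono}. If $r\ne\alpha$, then $|\delta'|=|\delta|$, and the claim follows. If $r=\alpha$, then $|\delta'|=-2$ and $|\delta|=0$. In this case $Z^j$ is of torsion type, so Lemma~\ref{lem:mono} gives $|e'_J|\le|e_J|-2$. This proves \eqref{eqn:degree}. Its two sides have the same parity.

Now consider the filtered map
\[
(\varphi,\can\circ\, t):A(\Phi Z)\oplus\Sigma^{-2}A(Z)\to B(Z).
\]
In degree $n$, the $E^2$-page of the target is the sum of the modules $Wt^aw_J$ with $j\in J$ and $|w_J|-2a=n$. If $a\ge1$, this module lies in the image of $\can\circ\, t$. If $a\le0$, then by \eqref{eqn:degree} there is $a'\ge0$ with $|u^{a'}w'_J|=n$. Since $\varphi(u)$ is a unit and $\sigma$ is bijective, $\varphi$ maps $Wu^{a'}w'_J$ onto $Wt^aw_J$. Thus the map is surjective on $E^2$. All three spectral sequences degenerate there by Lemma~\ref{lem:koszul}, and the filtrations are finite. So the map is surjective on $\pi_n$.
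\end{proof}

\subsection{The splitting}
Let $Z$ be a pointed $\T$-space and let $\ell\ge0$. Put $Z_r=\Phi^{\ell-r}Z$ for $0\le r\le\ell$. Let $F_\ell(Z)$ be the fiber of
\begin{equation}\label{eqn:F}
\prod_{r=0}^\ell A(Z_r)\to\prod_{r=0}^\ell B(Z_r),\qquad(y_r)\mapsto\bigl(\can(y_r)-\varphi(y_{r-1})\bigr),
\end{equation}
where $y_{-1}=0$. The functor $F_\ell$ inverts $\T$-equivalences and commutes with suspension and finite wedges. We let $W$ act on $\pi_nA(Z_r)$ and $\pi_nB(Z_r)$ through $\sigma^r$. This makes \eqref{eqn:F} $W$-linear on homotopy groups. It does not change the isomorphism class of a module of finite length.

For a basic space $Z$, define $h_r(Z)=0$ if $Z=X_g(\mu)$ is of torsion type and $p^{r+1}\nmid g$. Otherwise, define $h_r(Z)=z^{\ev(Z)}+z^{\od(Z)}$. Extend $h_r$ multiplicatively to products. For a product of height $r$, we have $h_r(Z)=0$ exactly when $r\ge\alpha$.

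\begin{thm}\label{thm:split}
Let $Z$ be a product of height $\ell$. For every $n$, the map \eqref{eqn:F} is surjective on $\pi_n$, and there is an isomorphism of $W$-modules
\[
\pi_nF_\ell(Z)\oplus\bigoplus_{r=0}^\ell\pi_nB(Z_r)\simeq\bigoplus_{r=0}^\ell\pi_nA(Z_r).
\]
Moreover, $p^{\ell+1}$ kills $\pi_nF_\ell(Z)$, and for $0\le r\le\ell$,
\begin{equation}\label{eqn:series}
\sum_n\rho_r\bigl(\pi_nF_\ell(Z)\bigr)z^n=\frac{z\,h_r(Z_r)}{(1+z)(1-z^2)}.
\end{equation}
\end{thm}

\begin{proof}
Fix $n$. Let $L_r$ be the module of tuples $(y_0,\dots,y_r)$, with $y_i\in\pi_nA(Z_i)$, such that $\can(y_i)=\varphi(y_{i-1})$ for $0\le i\le r$. Put $L_{-1}=0$. Then $L_r$ is the kernel of
\[
\psi_r:L_{r-1}\oplus\pi_nA(Z_r)\to\pi_nB(Z_r),\qquad(y,y_r)\mapsto\can(y_r)-\varphi(y_{r-1}).
\]

We show by induction on $r$ that $\psi_r$ is surjective on the submodule $L_{r-1}\oplus t\,\pi_{n+2}A(Z_r)$. For $r=0$, the target vanishes by Lemmas~\ref{lem:pivot} and~\ref{lem:koszul}. Let $r\ge1$ and $\xi\in\pi_nB(Z_r)$. By Lemma~\ref{lem:span}, we can write $\xi=\varphi(x)+\can(tx')$ with $x\in\pi_nA(Z_{r-1})$. By induction, there are $y\in L_{r-2}$ and $x''\in\pi_{n+2}A(Z_{r-1})$ such that $\can(x-tx'')=\varphi(y_{r-2})$. This means that $(y,x-tx'')\in L_{r-1}$. Since $p$ divides $\varphi(t)$, we get
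\[
\xi\equiv\varphi(x-tx'')+\can(tx')\pmod{p\,\pi_nB(Z_r)}.
\]
So the restricted map is surjective modulo $p$. Its target is killed by a power of $p$, so it is surjective.

Put $\beta=\min(r,\alpha)$. By Lemmas~\ref{lem:pivot} and~\ref{lem:koszul}, $\pi_nB(Z_r)$ is a free $W_\beta$-module. The same lemmas show that $p^\beta$ kills $t\,\pi_{n+2}A(Z_r)$. They also show that it kills $\pi_nA(Z_i)$ for $i<r$, and hence $L_{r-1}$. So the restricted map is a surjection of $W_\beta$-modules onto a free one. It has a section, and therefore
\begin{equation}\label{eqn:step}
L_r\oplus\pi_nB(Z_r)\simeq L_{r-1}\oplus\pi_nA(Z_r).
\end{equation}
Since every $\psi_r$ is surjective, we can solve the equations in \eqref{eqn:F} one at a time. So \eqref{eqn:F} is surjective on all homotopy groups, and $\pi_nF_\ell(Z)=L_\ell$. With \eqref{eqn:step}, this proves the first assertion.

It remains to compare the two sides of \eqref{eqn:step}. Let $N$ be the number of generators of $\pi_*A(Z_r)$ in Lemma~\ref{lem:koszul} whose degree has the parity of $n$. Let $N_0$ be the number of these whose degree is at most $n$. If $r\ge\alpha$, then $\pi_nA(Z_r)$ and $\pi_nB(Z_r)$ are both isomorphic to $W_\alpha^N$. So $L_r\simeq L_{r-1}$.

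Suppose $r<\alpha$. The ring $A_*/p^rt$ is $W_{r+1}$ in even degrees $\ge0$ and $W_r$ in even degrees $<0$. So
\[
\pi_nA(Z_r)\simeq W_{r+1}^{N_0}\oplus W_r^{N-N_0},\qquad\pi_nB(Z_r)\simeq W_r^N.
\]
Thus the passage from $L_{r-1}$ to $L_r$ adds $N_0$ to $\rho_r$ and leaves every other $\rho_i$ unchanged. In this case, the factor chosen in Lemma~\ref{lem:pivot} has $\od=\ev+1$, so that
\[
\sum_{J\ni j}z^{|w_J|}=\frac{z}{1+z}\,h_r(Z_r).
\]
The number $N_0$ is the coefficient of $z^n$ in this polynomial divided by $1-z^2$. This proves \eqref{eqn:series}, and also that $\rho_r(L_\ell)=0$ for $r>\ell$.
\end{proof}

\section{Applications of Theorem~\ref{thm:split}}\label{sec:appl}
In this section, we prove the theorems of the introduction.

\subsection{From $K$-theory to $\TC$}
We have $\THH(R)=\bigoplus_mE\otimes X(m)$, and its Frobenius at $p$ is given on the summands by \eqref{eqn:fixed} and \eqref{eqn:frob} (see \cite[Theorem 7.1]{HM1} and \cite{Sp}). The Tate constructions at the other primes vanish. Both $\sN$ and its complement are stable under multiplication by $p$. So $\THH(R)=\sY\oplus\sY'$ as cyclotomic spectra, where $\sY$ is the sum over $m\in\sN$ and $\sY'$ is the sum over $m\notin\sN$.

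Let $K^{\rm inf}$ be the fiber of the cyclotomic trace $K\to\TC$. It is invariant under nilpotent extensions \cite[Theorem 7.0.0.2]{DGM}. It also takes Milnor squares to cartesian squares (see \cite{GH}, and \cite[\S3]{LT} for the integral statement).

\begin{lem}\label{lem:KTC}
There is an equivalence $K(R)\simeq K(k)\oplus\TC(\sY)$.
\end{lem}

\begin{proof}
Let $\sF$ be the family of subsets $S\subset\{1,\dots,d\}$ that contain no $S_i$. Put $k[S]=k[x_j:j\in S]$. These rings are quotients of $R$, and form a diagram under the maps that set variables equal to zero. The ring $R_{\rm red}$ is the Stanley--Reisner ring of $\sF$. We claim that
\[
K^{\rm inf}(R)\simeq K^{\rm inf}(R_{\rm red})\simeq\lim_{S\in\sF}K^{\rm inf}(k[S]).
\]
The second equivalence holds for any nonempty family closed under taking subsets. It is clear if the family has a largest member. Otherwise, the family is a union of two smaller ones. This gives a Milnor square of Stanley--Reisner rings, and we conclude by induction.

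We have $K(k[S])\simeq K(k)$, and the poset $\sF$ is contractible. So the fiber of $K(R)\to K(k)$ is the fiber of $\TC(R)\to\lim_S\TC(k[S])$.

Let $S_0$ be the support of $m$. The weight $m$ part of $\THH(k[S])$ is $E\otimes D(m)_+$ if $S\supset S_0$, and is zero otherwise. If $m\in\sN$, this diagram is zero on $\sF$. If $m\notin\sN$, it is right Kan extended from the object $S_0\in\sF$, so its limit is $E\otimes D(m)_+=E\otimes X(m)$. Thus $\sY'\to\lim_S\THH(k[S])$ is an equivalence, and the fiber in question is $\TC(\sY)$. Finally, $R\to k$ has a section.
\end{proof}

\begin{lem}\label{lem:rays}
Fix $n$. For all sufficiently large $\ell$,
\[
\pi_n\TC(\sY)\simeq\bigoplus_{m\in\sN,\ v(m)=0}\pi_nF_\ell\bigl(X(p^\ell m)\bigr).
\]
\end{lem}

\begin{proof}
Let $\sY_r$ be the part of $\sY$ with $v(m)=r$. For each such weight, some $\theta_i$ is at least $p^r/\max_ja_j$. By Theorem~\ref{thm:HM} and Proposition~\ref{prop:wedge}, $E\otimes X(m)$ has no homotopy below degree $2\lceil\theta_i\rceil-2$. So the connectivity of $\sY_r$ tends to infinity with $r$. Hence $\sY=\prod_r\sY_r$, and homotopy orbits, homotopy fixed points and the Tate construction all commute with this product.

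By \cite[Corollary 1.5]{NS}, $\TC(\sY)$ is the fiber of $\can-\varphi:\sY^{h\T}\to\sY^{t\T}$. It is therefore the limit of the spectra $\TC(\sY_{\le\ell})$, where $\sY_{\le\ell}$ is the quotient of $\sY$ by the sum of the $\sY_r$ with $r>\ell$. The fiber of $\TC(\sY_{\le\ell})\to\TC(\sY_{\le\ell-1})$ is $\Sigma(\sY_\ell)_{h\T}$. So the tower is eventually constant on each homotopy group. Since homotopy orbits commute with direct sums, induction on $\ell$ also shows that the natural map
\[
\bigoplus_{m\in\sN,\ v(m)=0}F_\ell(X(p^\ell m))\to\TC(\sY_{\le\ell})
\]
is an equivalence.
\end{proof}

\subsection{Monomial complete intersections}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $m\in\sN$ with $v(m)=0$. The series $H_{p^rm}$ is divisible by $z^{2\lceil p^r\theta_i\rceil-1}$ whenever $\theta_i>0$. So we can choose $\ell$ in Lemma~\ref{lem:rays} such that $H_{p^rm}$ has no $z^n$ term for any such $m$ and any $r>\ell$.

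The space $X(p^\ell m)$ is a smash product. There is one factor for each $S_i$ with $\theta_i>0$, and it is described by Proposition~\ref{prop:wedge}. Each remaining nonzero coordinate $m_j$ gives a factor $\Sym^{p^\ell m_j}(\T)_+$, which is $\T$-equivalent to $Y_0(p^\ell m_j)$. A suspended torus is a wedge of spheres. So, after suspension, $X(p^\ell m)$ is a finite wedge of suspensions of products of basic spaces. In each product, the greatest common divisor of the levels equals that of the coordinates of $p^\ell m$. So each has height $\ell$, and Theorem~\ref{thm:split} applies to it.

Let $0\le r\le\ell$. Since $\lfloor(\lceil\theta\rceil-1)/p\rfloor=\lceil\theta/p\rceil-1$, the functor $\Phi^{\ell-r}$ takes these summands to the corresponding summands for the weight $p^rm$. We add up their polynomials $h_r$, with a factor $z$ for each suspension. Write $\theta,I,g,\mu,\epsilon,\eta_i$ for the data of $S_i$ at the weight $p^rm$. If $\theta>0$, the factor attached to $S_i$ contributes
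\[
(1+z)^{|S_i|-|I|}\Bigl(h_r(X_g(\mu))+z^{2\lceil\theta\rceil-2}(1+z)\bigl((1+z)^{|I|-1}-1\bigr)\Bigr).
\]
Here $h_r(X_g(\mu))$ is $z^{2\lfloor\theta\rfloor}(1+z)$ if $\theta\notin\Z$, and is $\epsilon z^{2\theta-1}(1+z)$ if $\theta\in\Z$. In both cases, the contribution equals $(1+z)^{|S_i|}\eta_i$. Each remaining nonzero coordinate contributes $1+z$, and $\eta_i=1$ when $\theta_i=0$. The total is $(1+z)^{s(m)}\prod_i\eta_i$.

By \eqref{eqn:series}, $L_n(m):=\pi_nF_\ell(X(p^\ell m))$ is a $W$-module of finite length, and $\rho_r(L_n(m))$ is the coefficient of $z^n$ in $H_{p^rm}$ for $r\le\ell$. Both numbers vanish for $r>\ell$. We conclude by Lemmas~\ref{lem:KTC} and~\ref{lem:rays}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:trunc}]
Here $S_j=\{j\}$ and $\sN=\N^d\setminus\{0\}$. If $m_j$ is a positive multiple of $a_j$, then $\eta_j=\epsilon_jz^{2m_j/a_j-1}$. Otherwise, $\eta_j=z^{2\lfloor m_j/a_j\rfloor}$. Only finitely many $m$ contribute in each degree. The formula follows by adding the series $H_m$ with $v(m)=r$.
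\end{proof}

\subsection{Group algebras}\label{sec:groups}

\begin{proof}[Proof of Theorem~\ref{thm:group}]
Write $G=\prod_{j=1}^d\Z/a_j$, where the $a_j$ are powers of $p$. Then $k[G]\simeq k[x_1,\dots,x_d]/(x_1^{a_1},\dots,x_d^{a_d})$. Fix $r$. For $e\in\{r,r+1\}$, put
\[
P_{j,e}=1+\sum_{\mu>0,\ p^e\mid\mu}h_r(X_{a_j}(\mu)).
\]
The weights with $v(m)=r$ are those in $p^r\N^d\setminus p^{r+1}\N^d$. So Theorem~\ref{thm:trunc} reads
\[
\sum_n\rho_r(L_n)z^n=\frac{z}{(1+z)(1-z^2)}\Bigl(\prod_jP_{j,r}-\prod_jP_{j,r+1}\Bigr).
\]
If $a_j\le p^r$, then $P_{j,e}=1$. If $a_j>p^r$, put $b=a_j/p^e$. Then
\[
P_{j,e}=\sum_{i\ge0}z^{2\lfloor i/b\rfloor}+\sum_{i\ge1}z^{2\lceil i/b\rceil-1}=\frac{b}{1-z^2}+\frac{bz}{1-z^2}=\frac{b}{1-z}.
\]
There are $d_r$ indices of the second kind, so $\prod_jP_{j,e}=|p^eG|/(1-z)^{d_r}$. This gives the formula.
\end{proof}

\begin{cor}
Let $G$ be a finite abelian group and let $q$ be a power of $p$. Write $G=G_p\times G'$, where $G_p$ is the Sylow $p$-subgroup, and write $\F_q[G']=\prod_\chi\F_{q_\chi}$. Let $c_r(n)$ be the coefficient of $z^n$ in the series of Theorem~\ref{thm:group} for $G_p$. Then
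\[
K_n(\F_q[G])\simeq\bigoplus_\chi\Bigl(K_n(\F_{q_\chi})\oplus\bigoplus_{r\ge0}W_{r+1}(\F_{q_\chi})^{c_r(n)-c_{r+1}(n)}\Bigr).
\]
In particular, for each $i\ge1$, the group $K_{2i}(\F_q[G])$ vanishes if and only if $G_p$ is cyclic.
\end{cor}

\begin{proof}
We have $\F_q[G]=\prod_\chi\F_{q_\chi}[G_p]$, so Theorem~\ref{thm:group} and \eqref{eqn:rho} give the isomorphism. The groups $K_{2i}$ of a finite field vanish for $i\ge1$ \cite{Q}. Finally, $c_0(2i)>0$ exactly when $d_0\ge2$.
\end{proof}

\begin{exms}
Let $i\ge1$ and put $b=i(i+1)/2$.
\begin{enumerate}
\item For $G=(\Z/p)^2$, we get
\[
K_{2i-1}(\F_q[G])\simeq\Z/(q^i-1)\oplus\F_q^{(p^2-1)b},\qquad K_{2i}(\F_q[G])\simeq\F_q^{(p^2-1)b}.
\]
\item For $G=(\Z/4)^2$, we get $K_{2i}(\F_2[G])\simeq(\Z/2)^{9b}\oplus(\Z/4)^{3b}$.
\item For $G=(\Z/p)^d$, we get $K_2(\F_q[G])\simeq\F_q^{(d-1)(p^d-1)}$, in agreement with \cite{Ma}.
\item For $R=k[x,y]/(xy)$, only the weights $m=(\mu,\mu)$ contribute, and $H_m=z^{2\mu}/(1-z^2)$. So the reduced $K$-groups vanish in odd degrees, and in degree $2i$ we get the big Witt vectors of length $i$. This agrees with \cite{H}.
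\end{enumerate}
\end{exms}

\end{document}
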